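\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Csp}{CSP}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\qup}[1]{\Q_\nearrow^{#1}}
\newcommand{\bB}{\mathfrak B}
\newcommand{\bJ}{\mathfrak J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title{Structures preserved by transitive actions of $\Aut(\Q;<)$}
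\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{constraint satisfaction problem, complexity dichotomy, first-order reduct, Johnson graph, temporal reasoning, canonical function, local consistency}

\begin{document}

\begin{abstract}
We show that if a countable structure with a finite relational signature is preserved by a transitive action of $\Aut(\Q;<)$, then its constraint satisfaction problem is in P or NP-complete. Up to isomorphism, these structures are the first-order reducts of the structures $\bJ^<(k)$ on the increasing $k$-tuples of rationals. The theorem extends the complexity dichotomy of Bodirsky and Bodor for primitive actions of $S_\omega$, and that of Bodirsky and K\'ara, which is the case $k=1$. All tractable cases are solved by one algorithm, which combines local consistency on a finite sample with linear algebra modulo~$2$.
\end{abstract}

\maketitle
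\tableofcontents

\section{Introduction}
Bulatov~\cite{Bul} and Zhuk~\cite{Zhu} proved that the constraint satisfaction problem (CSP) of a finite structure is in P or NP-complete. Bodirsky and Pinsker conjectured the same for reducts of finitely bounded homogeneous structures~\cite{BPP}. Bodirsky and Bodor~\cite{BB} confirmed this for structures preserved by a primitive action of $S_\omega=\Sym(\N)$, that is, for the first-order reducts of the Johnson graphs $\bJ(k)$. Their main tool is a Ramsey expansion $\bJ^<(k)$ of $\bJ(k)$, which lives on the $k$-element subsets of $\Q$ and can compare their elements. They propose to study next the actions of other automorphism groups on finite subsets.

We classify the complexity of all first-order reducts of $\bJ^<(k)$ itself. The answer is of a different kind than for $\bJ(k)$. There, every tractable reduct is homomorphically equivalent to a one-element structure or to a reduct of $(\N;=)$. Here there are tractable reducts in which all $k$ coordinates matter, and in which orders are independent, interleaved, or nested lexicographically.

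The case $k=1$ is the classification of temporal CSPs by Bodirsky and K\'ara~\cite{BK}. The structure $\bJ^<(2)$ is the standard representation of Allen's Interval Algebra. Its languages of binary relations were classified by Krokhin, Jeavons, and Jonsson~\cite{KJJ}. Bodirsky, Jonsson, Martin, Mottet, and Semani\v{s}inov\'a~\cite{BJMMS} allow relations of any arity, also for products, but require that certain basic relations are present. Bodirsky and Grzywaczyk~\cite{BG} recently studied fixed-point definability for expansions of finitely many disjoint copies of $(\Q;<)$. One obstacle to treating arbitrary reducts is that their model-complete cores need not be interpretable in $(\Q;<)$~\cite{BBM}.

\subsection{Contributions}
Our main result is the following; the terminology is explained in Section~\ref{sec:prelim}.

\begin{thm}\label{thm:main}
Let $k\in\N$ and let $\bB$ be a first-order reduct of $\bJ^<(k)$ with a finite relational signature. If $\bB$ has an Ol\v{s}\'ak polymorphism modulo $\Aut(\Q;<)$, then $\Csp(\bB)$ is in P. Otherwise, $\Csp(\bB)$ is NP-complete.
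\end{thm}

This yields the dichotomy for all structures preserved by a transitive action of $\Aut(\Q;<)$. It also covers product actions, among them the action of $\Sym(\N)\wr\Sym(\{1,2\})$ on $\N^2$ singled out in~\cite{BB} (Corollary~\ref{cor:main}). The algorithm depends on $\bB$ only through $k$ and the maximal arity of its relations.

The hardness part is a special case of a theorem of Mottet~\cite{Mot}. It rests on approximate hypergraph colouring, so, in contrast to~\cite{BB}, we do not show that the hard structures primitively positively construct all finite structures. Our contribution is the tractability part.

We classify neither the reducts nor their cores. Instead, we take the certificate computed by the algorithm and improve it in at most $k$ rounds, each of which removes at least one coordinate from every variable. A round has three ingredients. From the Ol\v{s}\'ak polymorphism we obtain a version of the operation $pp$ of~\cite{BK} for each independent order (Section~\ref{sec:minimal}). We then show that near the diagonal the polymorphism does not disturb the coordinates that are to be removed (Section~\ref{sec:diagonal}). Finally, we fix these coordinates in such a way that a certificate for the other coordinates survives (Section~\ref{sec:fix}).

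Several ideas are borrowed. The analysis of the set of variables with minimal value by Boolean operations goes back to~\cite{BK}. Endomorphisms with minimal range are used as in~\cite{MP,BB}. Sampling was introduced in~\cite{BMT}; it was combined with singleton and affine relaxations for temporal CSPs by Mottet~\cite{Mot} and Zhuk~\cite{ZhuS}. Our consistency notion is a variant of cohomological consistency~\cite{OC}. Polymorphisms are applied to conditioned certificates also in~\cite{ZhuS,BG}.

\section{Preliminaries}\label{sec:prelim}
We write $[n]$ for $\{1,\dots,n\}$, $G$ for $\Aut(\Q;<)$, and $G_A$ for the pointwise stabiliser of a finite set $A\subseteq\Q$. The \emph{type over $A$} of a tuple of rationals, or of a tuple of such tuples, is its orbit under $G_A$. We write $x\sim y$ if $x$ and $y$ have the same type over $\emptyset$. Equal entries are called \emph{tied}. When we define a function with values in a countable linear order, such as a set of lexicographically ordered tuples, this order is tacitly embedded into $\Q$.

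\subsection{Concepts from constraint satisfaction}
The structure $\bJ^<(k)$ has the domain $\qup{k}=\{x\in\Q^k\mid x_1<\dots<x_k\}$ and the binary relations $x_i<y_j$ and $x_i=y_j$, for $i,j\in[k]$. Its first-order reducts are the structures on $\qup{k}$ with $G$-invariant relations. A $6$-ary polymorphism $f$ is \emph{Ol\v{s}\'ak modulo $G$} if
\begin{equation}\label{eq:olsak}
f(t,t,s,s,s,t)\sim f(t,s,t,s,t,s)\sim f(s,t,t,t,s,s)
\end{equation}
for all finite tuples $t,s$ of the same length. Note that in each of the six positions the three argument lists contain both $t$ and $s$.

\begin{thm}[Mottet~\cite{Mot}, based on~\cite{DRS,BBKO}]\label{thm:hard}
Let $\bB$ be a countable structure with a finite relational signature that is preserved by an oligomorphic group. If no polymorphism of $\bB$ satisfies~\eqref{eq:olsak}, where $\sim$ is orbit equivalence for this group, then $\Csp(\bB)$ is NP-hard.
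\end{thm}

\subsection{Invariant preorders}
The following is well known for linear orders on a single orbit (see~\cite{RRSSS}).

\begin{lem}\label{lem:pieces}
Let a finite power $H$ of $G$ act on tuples each of whose coordinates is assigned to one factor. Let $\preceq$ be an $H$-invariant linear preorder on a finite disjoint union of orbits. Then this union splits into finitely many invariant convex sets, called \emph{pieces}, of two kinds. Either all elements of the piece are equivalent (it is a \emph{point}), or the piece has a sign and each of its orbits has a \emph{leading coordinate} $\lambda$, all from the same factor, such that $\pm x_\lambda<\pm y_\lambda$ implies $x\prec y$.
\end{lem}
\begin{proof}
After deleting repeated coordinates, an orbit is a convex open subset of $\Q^m$. Within an open box contained in it, the comparison of $x$ and $y$ depends only on the sign vector of $y-x$. Call this vector positive if $x\prec y$. If no sign vector without zeros is positive, then all elements of a box, and hence of the orbit, are equivalent. Otherwise, turn a positive $\sigma$ without zeros into $-\sigma$ one coordinate at a time. We find a coordinate $\lambda$ and signs $\tau$ for the other coordinates such that $(\sigma_\lambda,\tau)$ is positive and $(-\sigma_\lambda,\tau)$ is not. So a step with signs $(\sigma_\lambda,-\tau)$ does not go down. Every step with sign $\sigma_\lambda$ in coordinate $\lambda$ is composed of steps of these two kinds. Hence $\lambda$ is leading in boxes, and, by subdividing segments, on the orbit.

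Let $O'$ be an orbit with a leading coordinate and let $x$ be in another orbit $O$. The leading values of the elements of $O'$ below and above $x$ are separated by a threshold in $\mathbb R\cup\{\pm\infty\}$, which depends equivariantly on $x$. If it is infinite, $O$ lies on one side of $O'$. Otherwise it is a coordinate of $x$ from the same factor. As it is monotone along $\preceq$, it is the leading coordinate of $O$, with the same sign.
\end{proof}

The stabiliser of a leading value is again a power of $G$. Applying the lemma repeatedly, we assign to each orbit a \emph{word}, an alternating sequence of names of pieces and signed coordinates, such that $\preceq$ is the lexicographic order of the words. In particular, two elements are equivalent if and only if their words have the same shape and the coordinates in corresponding positions are tied.

\subsection{Systems and canonical maps}
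For the induction we need variables of different dimensions. A \emph{system} of arity $r\geq2$ consists of a finite set $V$ of variables with domains $D_v=\qup{k_v}$ and of $G$-invariant sets $R_U\subseteq\prod_{v\in U}D_v$, for $U\subseteq V$ with $|U|\leq r$, which are closed under restriction. A \emph{section} on any $U\subseteq V$ is an assignment whose restrictions to at most $r$ variables lie in these sets. A \emph{solution} is a section on $V$.

The coordinates of $D_v$ are the \emph{letters} of $v$; different variables have different letters. A \emph{configuration} is a finite tuple of elements of the disjoint union of the $D_v$. It may contain several elements of the same $D_v$. An $n$-ary \emph{map} is a family of functions $D_v^n\to D_v$, applied to configurations componentwise. An \emph{operation} is a map that sends sections to sections.

A map is \emph{canonical over $(A_1,\dots,A_n;A)$} if the type of its output over $A$ depends only on the type of the $i$-th argument over $A_i$, for $i\in[n]$. Empty sets are not mentioned. For such a map, the comparison of output values is an invariant preorder, so every output letter has a piece and a word on each orbit of arguments. The next lemma is the usual consequence of the product Ramsey theorem and compactness~\cite{BPT,BP}.

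\begin{lem}[Canonisation]\label{lem:canon}
Consider a set of requirements of the form ``if the arguments have these types over $A_1,\dots,A_n$, then the output has one of those types over $A$''. Suppose that for every finite subset of $\Q$ some map meets them on all arguments with entries from this subset. Then they are met by a map that is canonical over $(A_1,\dots,A_n;A)$.
\end{lem}

A map is \emph{uniform} if the type of its output depends only on the joint type of its arguments. Applying Ramsey's theorem to all arguments simultaneously shows in the same way that if some operation satisfies~\eqref{eq:olsak} for all configurations, then a uniform one does. We call it a \emph{uniform Ol\v{s}\'ak operation}.

\section{Transitive Actions of \texorpdfstring{$\Aut(\Q;<)$}{Aut(Q;<)}}

\begin{prop}\label{prop:actions}
\leavevmode
\begin{enumerate}
\item A countable structure preserved by a transitive action of $G$ is isomorphic to a first-order reduct of $\bJ^<(k)$, for some $k$.
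\item A structure on $\qup{k_1}\times\dots\times\qup{k_m}$ preserved by $G^m$ is homomorphically equivalent to a first-order reduct of $\bJ^<(k_1+\dots+k_m)$.
\end{enumerate}
\end{prop}
\begin{proof}
Truss~\cite{Tru} proved that every subgroup of countable index in $G$ is of the form $G_A$ for a finite $A$. The action on the cosets of $G_A$ is the action on $\qup{|A|}$, which gives (1). For (2), consider the substructure on the tuples whose concatenation is increasing. It is a first-order reduct of $\bJ^<(k_1+\dots+k_m)$. The whole structure embeds into it, by moving the $m$ factors into consecutive intervals.
\end{proof}

\section{The Algorithm}\label{sec:algorithm}

\begin{defi}
An \emph{$\ell$-family} $\cS$ of a system consists of finite non-empty sets $S_U$ of sections on $U$, for $|U|\leq\ell$, such that restriction maps $S_W$ onto $S_U$ whenever $U\subseteq W$. For $u\in S_U$, the \emph{conditioned} family $\cS|u$ is the $(\ell-|U|)$-family whose sections on $W$ are the restrictions of those sections in $S_{U\cup W}$ that extend $u$.

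A \emph{parity solution over $A$} assigns to each $U$ a formal sum $\sigma_U$, with coefficients modulo~$2$, of types over $A$ of sections in $S_U$, such that $\sigma_\emptyset\neq0$ and $\sigma_W$ restricts to $\sigma_U$ for $U\subseteq W$. The family is \emph{strong over $A$} if each $\cS|u$ has a parity solution over $A$.
\end{defi}

\begin{lem}\label{lem:strong}
\leavevmode
\begin{enumerate}
\item Let $\cS$ be an $\ell$-family that is strong over $A$ and let $u\in S_U$. Then $\cS|u$, viewed as an $(\ell-2|U|)$-family, is strong over $A$ together with the entries of $u$.
\item Let $\cS^i$ be $\ell$-families that are strong over $A_i$. Let $h$ be canonical over $(A_1,\dots,A_n;A)$ and send their sections to sections. Then the sets $h(S^1_U\times\dots\times S^n_U)$ form an $\ell$-family that is strong over $A$.
\item For fixed $k,r,\ell$ and systems with all $k_v\leq k$, one can decide in polynomial time whether there is a strong $\ell$-family with entries in $[k|V|]$. There is one if the system has a solution.
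\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $(\cS|u)|w=\cS|(u\cup w)$. In this family, a type on $W$ over $A$ and the entries of $u$ is the same thing as a type on $U\cup W$ over $A$.

(2) The image conditioned on $h(u^1,\dots,u^n)$ contains the image of the families $\cS^i|u^i$. Push the product of their parity solutions forward along the action of $h$ on types.

(3) Start with all sections on at most $\ell$ variables with entries in $[k|V|]$. Delete a section if one of its restrictions has been deleted, if it has no extension to some larger set of size at most $\ell$, or if the linear equations for a parity solution conditioned on it are unsolvable. No section of a strong family is ever deleted, and what remains in the end is empty or a strong family. A solution can be moved into $[k|V|]$, and its restrictions form a strong family.
\end{proof}

Sections~\ref{sec:minimal} to~\ref{sec:fix} prove the following.

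\begin{prop}\label{prop:round}
For all $r$ and $\ell'\geq r$ there is an $\ell$ with the following property. For every system of arity $r$ with a uniform Ol\v{s}\'ak operation and a strong $\ell$-family, there is a system of arity $r$ on the same variables, with dimensions $k'_v\leq\max(k_v-1,0)$, which has a uniform Ol\v{s}\'ak operation and a strong $\ell'$-family, and which has a solution only if the given system has one.
\end{prop}

Fix such a system, its operation $f$, and its family $\cS$. We shall combine unboundedly many families by Lemma~\ref{lem:strong}(2), which costs nothing. But we condition only a bounded number of times in succession, each time on at most $\ell'$ variables. So all families below are $\ell'$-families if $\ell$ is large enough in terms of $\ell'$, and we no longer mention these numbers.

\section{Minimal Systems}\label{sec:minimal}

\subsection{Letters and coordinates}
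We first shrink the sets $R_U$ twice; solutions of the smaller system solve the given one.

Replace $R_U$ by the set of all $h(u^1,\dots,u^n)$, where $h$ is an operation and $u^i\in S_U$. All operations remain operations. Canonising $h$ over the entries of the $u^i$ and applying it to the families $\cS|u^i$ shows:
\begin{enumerate}
\item[(F)] For $|U|\leq2$, every type in $R_U$ is the type of the only section on $U$ of some strong family.
\end{enumerate}
Next, choose a canonical unary operation $e$ for which the set $\cK$ of types of pairs of outputs is minimal under inclusion. Passing to a power, we may assume $e(e(X))\sim e(X)$ for all configurations $X$. A \emph{$\cK$-configuration} is one whose pairs have types in $\cK$; its type is fixed by $e$. We keep only the $\cK$-configurations in $R_U$, replace all families by their images under $e$, and from now on compose every operation with $e$ on the left. Then (F) still holds. If $g$ is a canonical unary operation, then $e\circ g\circ e$ was an operation before this change, so by minimality:
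\begin{enumerate}
\item[(K)] Every canonical unary operation permutes $\cK$.
\end{enumerate}
Composing $f$ with a power of its diagonal, we may assume $f(X,\dots,X)\sim X$ for all $\cK$-configurations $X$.

Every letter $i$ has a piece $\pi(i)$ and a word with respect to $e$. We number the pieces in increasing order. Let $\cl(i)$ be the set of letters in the word of $i$, and call $i$ \emph{constant} if $\cl(i)=\emptyset$. The map that replaces $x_i$ by $\pi(i)$ for constant $i$, and by $(\pi(i),x_i)$ otherwise, fixes all types in $\cK$. Precomposing $e$ with it, we may assume that constant letters occur in no word.

The leading coordinate $\lambda(i)$ of a non-constant letter is its \emph{base}, and $j$ is a \emph{top letter} if $\lambda(j)=j$. The top letters in one piece form a \emph{class}. From $e\circ e\sim e$ we obtain that bases are top letters, that pieces with top letters have sign $+$, that the bases of the letters in one piece lie in one class, and that $\cl(i')\subseteq\cl(i)$ for $i'\in\cl(i)$.

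Two letters $i,i'$ are \emph{alike} if they are tied in some $\cK$-pair. Their words then match $\cl(i)$ bijectively with $\cl(i')$, and in any $\cK$-pair they are tied if and only if all matched letters are. So matched letters are alike, and letters alike to top letters are top letters. A top letter $j$ is \emph{pure} if $\cl(i)=\cl(j)$ for all $i\in\cl(j)$, and \emph{impure} otherwise. Letters alike to pure letters are pure, and two alike pure letters are tied as soon as one matched pair is. For every non-constant $i$ the set $\cl(i)$ contains a pure letter, namely the base of any $i'\in\cl(i)$ for which $\cl(i')$ is minimal.

For each set of mutually alike top letters fix a value $b$ that they take in the range of $e$. The pairs $(x,i)$ with $e(x)_{\lambda(i)}=b$ form one orbit for each such $i$, under the stabiliser of the entries that make up the word $b$. The pieces into which $e(x)_i$ splits these orbits are called \emph{subpieces}. We give them distinct numbers, increasing for each $b$, and write $\pi'(i)$ for the subpiece of $i$. A letter is \emph{loose} if its subpiece is not a point; top letters are not loose. A \emph{line} in a configuration is a maximal set of loose letters with the same subpiece and tied bases.

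\emph{Coordinates} for an element of $D_v$ are values $a_j$ for its top letters, increasing within each class, and values $y_i$ for its loose letters, increasing along each line. They determine the element $\iota(a,y)$ with entries
\[
\iota(a,y)_i=\big(\pi(i),\ \pm a_{\lambda(i)},\ \pi'(i),\ y_i\big),
\]
where $\pm$ is the sign of $\pi(i)$ and undefined components are omitted. The coordinates \emph{of} an element are its top and loose entries. A pair is \emph{generic} if no top letter of one element is tied with a top letter of the other.

\begin{lem}\label{lem:coord}
\leavevmode
\begin{enumerate}
\item The type of a configuration $\iota(a,y)$ depends only on the order of $a$ within each class and the order of $y$ along each line.
\item If $X$ is a $\cK$-configuration with coordinates $(a,y)$, then $\iota(a,y)\sim X$.
\item Every generic pair $\iota(a,y)$ is a $\cK$-pair.
\end{enumerate}
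\end{lem}
\begin{proof}
(1) is immediate. (2) follows from $X\sim e(X)$ and the definition of pieces and subpieces. For (3), realise the given orders of the classes in consecutive intervals, fill in the other letters, and apply $e$.
\end{proof}

Thus we may reassign the top values of a section freely, as long as the order within each class is kept. From now on, pieces and words of a map refer to its composition with $\iota$, and to the group with one factor for each class and each subpiece (for a canonical map, in each argument). Leading coordinates are top coordinates, because loose values are compared only when top values are tied.

\begin{lem}\label{lem:companion}
Let $j$ be pure and $j'$ alike to $j$. There is a $\cK$-pair $(x,x')$ in which the tied top letters are exactly the matched top letters of $\cl(j)$ and $\cl(j')$, and in which on each line the letters of $x'$ are all above or all below those of $x$, the side depending only on the subpiece. We call $x'$ a \emph{companion} of $x$ at $j$.
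\end{lem}
\begin{proof}
Take two elements that agree in the matched letters, such that in every interval between these common entries the entries of the second element are above those of the first. Apply $e$. The side is given by the sign of the subpiece.
\end{proof}

\begin{lem}\label{lem:perm}
For every canonical unary operation there is a permutation $\mu$ of the classes with the following property. The letters of each class $L$ lie in one piece, and for each variable their leading coordinates are its letters in $\mu(L)$, in increasing or decreasing order according to the sign of the piece.
\end{lem}
\begin{proof}
By (K) and Lemma~\ref{lem:coord}(3), two letters of a class occur in the range in either order. So the class lies in one piece, which is not a point. Hence generic pairs are sent to generic pairs, whose types depend only on the leading coordinates. As the operation is injective on $\cK$, every top letter is a leading coordinate. The statement follows by counting.
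\end{proof}

Applying this to the diagonal of a canonical operation of higher arity, we see that all leading coordinates for a class $L$ belong to one argument. We call this argument \emph{dominant} for $L$.

\subsection{Splices}

\begin{prop}\label{prop:splice}
Let $L$ be a class. Possibly after reversing the order on $L$, there is a binary operation $p$, canonical over $0$ in its first argument, with the following property for all $\cK$-configurations $t,s$. Call a letter of $L$ \emph{left} if its value in $t$ is at most $0$. In $p(t,s)$ the left letters precede the other letters of $L$, strict inequalities of $t$ between left letters are preserved, and strict inequalities of $s$ between all other top letters are preserved.
\end{prop}
\begin{proof}
\emph{Step 1: a change of dominance.} Take $z\in\{t,s\}^6$ and, for each class $M$, ranks $r_M\colon[6]\to\N$ such that positions of equal rank have equal entries in $z$. Apply $f$ to six configurations, the $i$-th being $z_i$ with every top coordinate $a_j$, for $j\in M$, replaced by $(r_M(i),a_j)$. This defines a canonical binary operation.

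Suppose that its dominant argument for $L$ depended only on $z$. For $r_M(i)=i$ the operation arises from a canonical $6$-ary operation by identifying arguments, so the dominant argument is $z_i$ for a fixed $i$. If instead $t$ has rank $1$ and $s$ has rank $2$, then the three lists in~\eqref{eq:olsak} yield the same types. This is a contradiction.

Up to order isomorphism, any two choices of ranks are connected by moves that, in one class, give all positions of one of the two arguments new ranks above the old ones. So some move changes the dominant argument, say a move for $t$ in the class $M$. Choose a cut in $\Q$, and use the old ranks for the values of $M$ in $t$ below the cut and the new ranks for those above it. We obtain an operation $g(t,s)$ that is canonical over the cut. With the cut at one end of $\Q$ it is a canonical operation $g_0$ in which $s$ is dominant for $L$; with the cut at the other end, $t$ is dominant. Think of the cut as travelling from the first end to the second. The \emph{region} of an element of $t$ is the number of its letters in $M$ that the cut has crossed.

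\emph{Step 2: normalisation.} Let $\gamma$ be a canonical operation that inverts the diagonal of $g_0$ on $\cK$. Replace $g(t,s)$ by $g_0\big(\gamma s,\gamma g(t,\gamma s)\big)$. Now in region $0$ every top letter $j$ has the leading coordinate $s_j$, while in the last region the letters of $L$ still have leading coordinates from $t$. Iterating $g$ in its second argument, we may also assume $g(t,g(t,s))\sim g(t,s)$.

Call the piece that contains the letters of a class in region $0$ its \emph{home}. If in some region the letter $j$ is at home with leading coordinate $s_{j'}$, we say that $j$ is \emph{passed to} $j'$. By idempotence, $j'$ is then passed to itself.

\emph{Step 3: a sweep.} Given $N$ values, let $g^c$ be $g$ with the cut having crossed $c$ of them, and consider
\[
u(x)=g^1\big(x,g^2(x,\dots g^N(x,x)\dots)\big).
\]
Follow an output letter from the outside in. It is passed on until it leaves home, upwards or downwards, or until it reaches the innermost argument. By idempotence it can leave only when the cut has just crossed a letter of $x$ in $M$, and the course it takes does not depend on $x$. In a generic pair, letters that leave are ordered by the direction and time of leaving, and the others by the letters they reach. By Lemma~\ref{lem:canon} we may take $u$ to be canonical. Its leading coordinates are the crossed letters and the reached letters, respectively.

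Now apply Lemma~\ref{lem:perm}. The letters of $L$ leave, since they are not at home in the last region. So $\mu(L)=M$, and no other class has a letter that leaves. Thus $\mu$ fixes all other classes, and $M=L$. Moreover, the letters of $L$ leave in the same direction, one at each crossing, and two letters are never passed to the same letter.

For a class other than $L$, passing is an injective idempotent function in region $1$, hence the identity, and so on for the later regions. For $L$, suppose that the letters leave downwards; the other case is symmetric. Then the $\rho$-th lowest letter of a variable leaves in region $\rho$. By induction, it and the higher letters have so far been passed to themselves. In region $\rho$ it is below home, and therefore so are the lower letters. The higher letters are passed injectively to letters that are passed to themselves. So they are passed to themselves.

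If the letters that leave are not the ones crossed by the cut, then $u$ reverses $L$, and we replace the first argument $t$ by $u(t)$. Now $g$ has all the required properties except the one on inequalities between left letters. To get it, nest $g$ as above for all cuts up to $0$, with $s$ innermost, and canonise.
\end{proof}

We call $p$ the \emph{splice} for $L$. Clearly, $0$ may be replaced by any cut. We say that $t$ \emph{governs} the left letters and $s$ the other top letters. The \emph{iterated splice} $p(t^1,p(t^2,\dots p(t^n,s)\dots))$ orders the letters of $L$ by the first index at which they are left. Whenever we work with a class below, the argument is symmetric under reversing it, so we assume that no reversal is needed.

\begin{lem}\label{lem:nosplit}
For each class $L$ there is a $\cK$-configuration $X$ containing every type in $\cK$ such that the following holds for every value $c$ of $L$ in $X$ and every unary operation $u$. If, among the letters of $L$ with value at least $c$ in $X$, those that are lowest in $u(X)$ all have value $c$ in $X$, then all letters of $L$ with value $c$ are tied in $u(X)$.
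\end{lem}
\begin{proof}
By (K) and Lemma~\ref{lem:canon} there is an $N$ such that every unary operation maps the configuration of all elements with entries in $[N]$ to one that contains every type in $\cK$. Among these images choose $X$ with the most values in $L$. If the statement fails, form $p(X,p(u(X),X))$, with the outer cut just below $c$ and the inner cut just above the lowest letters in question. This is another such image, and it has more values in $L$.
\end{proof}

\subsection{Ties between pure letters}
A canonical binary operation is \emph{refining} if it preserves the strict inequalities between top letters of its first argument. A pure letter is \emph{free} if there is a refining $q$ such that $q(t,s)$ ties it with a letter only if $s$ does. Otherwise it is \emph{tame}.

\begin{lem}\label{lem:tame}
Let $j$ be tame. Then $j$ is the only top letter in $\cl(j)$, and all letters alike to $j$ are tame. A tie of $j$ with another letter is preserved by every refining operation if it holds in the first argument, and by every splice if it holds in an argument that governs both letters.
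\end{lem}
\begin{proof}
Write $p^c$ for the splice with the cut just above $c$. We first give a criterion: \emph{a pure letter $i$ is free if $p^{t_i}(t,s)$ ties it with a letter only when $s$ does.} Indeed, for values $c_1<\dots<c_N$ take the iterated splice of $p^{c_1}(t,s),\dots,p^{c_N}(t,s),t$, each cut just above its left letters, and canonise.

Suppose that $\cl(j)$ has two top letters. Let $i$ be its lowest letter in the class of $j$, and let $i'$ be another top letter in it. In $p^{t_i}(t,s)$ the letter $i'$ is governed by $s$. A tie of $i$ in the output gives a tie of $i'$, which must hold in $s$. By purity $i$ is tied in $s$. So $i$ is free, and hence so is $j$, a contradiction.

Let $h$ be a splice or a refining operation. By Lemma~\ref{lem:nosplit}, its diagonal preserves all ties between top letters, wherever the cut is. Let $j'$ be alike to $j$. Apply $e$ to two elements that have only the matched letters in common. As all letters in $\cl(j)$ have base $j$, we can put the other top letters in any order compatible with the tie. Since the outputs are tied, the words of $j$ and $j'$ with respect to $h$ agree, they depend only on the side of the cut on which these letters lie, and they contain no coordinates other than $t_j$ and $s_j$.

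If $h$ is refining and the word contains $s_j$, then $j$ is free. If $h$ is a splice and the word for the left side contains $s_j$, then $j$ is free by the criterion. If the word for the case that $s$ governs $j$ contains $t_j$, then $h(s,t)$, with the cut at $-\infty$, shows that $j$ is free. So none of this happens, which proves the statement about ties. Finally, if a refining operation showed that $j'$ is free, the common word would contain the coordinate of $s$, and $j$ would be free.
\end{proof}

A tie between letters of two variables is \emph{forced} if it holds in every section. A section is \emph{reduced} if all its ties between free letters are forced. By composition, a single refining operation $q$ works for all free letters. Apply it to $\cS$ successively with all the families from (F) as second arguments. We may therefore assume that all sections in $\cS$ are reduced.

\section{The Ol\v{s}\'ak Operation near the Diagonal}\label{sec:diagonal}
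A \emph{bundle} $\xi$ consists of six sets of coordinates for the same variable such that, for top letters $j<j'$ in one class, all six values of $j$ are below all six values of $j'$. Put $F(\xi)=f(\iota\xi^1,\dots,\iota\xi^6)$. A letter is \emph{steady} in $\xi$ if its six values agree. The \emph{defect} of $\xi$ is the set of top letters $j$ such that $j$, or some loose letter with base $j$, is not steady. As $f$ is uniform, the output letters of $F$ have pieces and words for the group that acts on the six components simultaneously.

Let $X$ be a $\cK$-configuration and $x$ an element of $X$ for the variable of $\xi$. We \emph{spread $\xi$ from $x$}, assigning a bundle to each element of $X$, as follows. In each class, letters tied with a letter of $x$ receive its six values from $\xi$, and the others receive steady values, in the order given by $X$. On a line through $x$, the letters of $x$ receive their values from $\xi$. Letters between them receive interpolated values, which are steady if the letters of $x$ on the line are. All other loose letters receive steady values in the order given by $X$.

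By Lemma~\ref{lem:coord}, each of the six resulting configurations has the type of $X$. So applying $F$ to these bundles is the restriction of a unary operation to $X$. The defect letters of every element are tied with defect letters of $x$. If $x'$ is a companion of $x$, then all its loose letters are steady, and we can give them increasing values far away from those of $x$. So the orbit of its bundle is determined by its variable and by the values that it shares with $\xi$.

On bundles with empty defect, $F$ preserves the types in $\cK$. So there the letters of a class lie in one piece, again called their \emph{home}, and $j$ has the leading coordinate $a_j$. Spreading to a companion shows that on these bundles a pure letter $j$ has the same word as all letters alike to it, and that this word contains only top coordinates from $\cl(j)$. Write $\delta$ for its value as a function of these coordinates. A bundle is \emph{straight} if every top letter is at home and its leading coordinate is one of its own six values.

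\begin{prop}\label{prop:regular}
A bundle in which all pure letters are steady is straight, and $F$ gives its pure letters the values $\delta$.
\end{prop}
\begin{proof}
Suppose not, and call the counterexamples with a defect of minimal size \emph{critical}. An \emph{anchor} of a critical bundle is a pure letter in $\cl(j)$, for some $j$ in the defect. Spread a critical $\xi$ from $x$. All pure letters stay steady, since they are not tied with impure ones. So every element either satisfies the proposition, or is critical and tied with $x$ in all defect letters. In the latter case it has an anchor tied with any given anchor of $x$. A companion of $x$ at a pure letter has empty defect.

\emph{Claim 1: anchors have the value $\delta$.} Let $j$ be an anchor of $\xi$. Take $X$ from Lemma~\ref{lem:nosplit} for the class of $j$, and in it an element $x$ with a companion at $j$. Spread $\xi$ from $x$, and put $c=x_j$. A letter above $c$ of a non-critical element is mapped above the companion's letter at $c$. A letter above $c$ of a critical element is mapped above that element's own letter at $c$. So Lemma~\ref{lem:nosplit} applies, and $j$ has the same value as the companion's letter.

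\emph{Claim 2: critical bundles are straight.} Suppose that $\xi$ is not, and let $j_0$ be an anchor of it. Start with the configuration of all $e(x)$, where $x$ ranges over the elements with entries in $[N]$ for the variable of $\xi$. Give the top letter $j$ of $e(x)$ the \emph{label} $x_j$. Go through the elements in the order of $x_{j_0}$. If the current element still has its initial labels, spread $\xi$ from it and apply $F$; we say that this happens at time $c=x_{j_0}$. An output letter that is at home inherits the label of its leading coordinate. A letter above or below home gets the label $N+c$ or $-(N+c)$, respectively. Throughout, a smaller label implies a smaller value within each class. In particular, tied letters of a class have the same label.

An element whose labels change at time $c$ is critical. So it has an anchor with label $c$, and by Claim~1 this label survives the step. Hence all labels that the element for $x$ ever has are of the form $x_j$ or $\pm(N+x_j)$. Each element changes its labels at some time, at the latest when its turn comes. At the first change it loses a label $x_j\neq c$: within a class the leading coordinates increase weakly, so they omit a letter unless the bundle is straight. From then on $x_j$ occurs in neither form.

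By Ramsey's theorem, the expression of the final labels in terms of $x$ is the same for all $x$ with entries in some large subset of $[N]$. So Lemma~\ref{lem:canon} gives a canonical unary operation whose effect on generic pairs does not depend on some top letter. This contradicts Lemma~\ref{lem:perm}.

Finally, let $j$ be any pure letter of a critical $\xi$. Spread $\xi$ in the configuration from Lemma~\ref{lem:nosplit}, starting from an element with a companion at $j$. By Claim~2 all strict inequalities between top letters are preserved. So the lemma applies, and $j$ has the value $\delta$. Thus $\xi$ is not a counterexample.
\end{proof}

\begin{prop}\label{prop:theta}
Fix a tame letter and a non-zero $\eps\in\{0,1\}^6$. Consider all bundles in which some letter $j$ alike to the fixed one has the value $0$ in the positions with $\eps_i=1$ and a common value $b>0$ in the others, and in which all other pure letters are steady. Then either $F(\xi)_j>\delta(0)$ for all of them, or there is a function $\theta_\eps$ such that $F(\xi)_j=\theta_\eps(b)$ for all of them.
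\end{prop}
\begin{proof}
Call $j$ \emph{low} in $\xi$ if it is below home, or at home with a leading coordinate that belongs to $j$ or to an earlier letter. If it is not low, then $F(\xi)_j>\delta(0)$.

Take $X$ from Lemma~\ref{lem:nosplit}, and in it an element $x$ with a companion $x'$ at $j$ for the variable of the fixed letter. Spread $\xi$ from $x$, let $\xi'$ be the bundle of $x'$, and put $c=x_j$. Elements without a letter of the class at $c$ are straight by Proposition~\ref{prop:regular}. So their letters above $c$ are mapped above every low letter at $c$. The other elements have their letters above $c$ mapped above their own letter at $c$. Hence, if the letter at $c$ is low in $\xi$ or in $\xi'$, Lemma~\ref{lem:nosplit} shows that it has the same output in both.

The orbit of $\xi'$ depends only on $\eps$, and $\xi$ and $\xi'$ share only the six values of $j$. So either $j$ is never low, or its word is always the word for this one orbit and involves only these six values.
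\end{proof}

\section{Fixing the Pure Letters}\label{sec:fix}
Fix a class $L$. For $j\in L$, let $\min(j)$ be the least value of $j$ in the finite family $\cS$. Note that $\min$ increases strictly along the letters of a variable. Fix $\rho\in L$. Let $\Pi$ be the set of $j\in L$ with $\min(j)<\min(\rho)$, and let $C$ be the set of letters alike to $\rho$ with $\min(j)=\min(\rho)$. A variable has at most one letter in $C$, and its earlier letters in $L$ belong to $\Pi$.

A section is \emph{normal} if the letters in $L\setminus\Pi$ are non-negative and those among them with value $0$ belong to $C$. The latter form its \emph{pattern}. Condition $\cS$ on a value of the variable of $\rho$ that attains $\min(\rho)$, and move $\min(\rho)$ to $0$. This gives a family $\cN_\rho$ of normal sections, strong over $0$, in which $\rho$ always belongs to the pattern.

\begin{prop}\label{prop:block}
If $\rho$ is pure, there are a set $\beta_\rho\subseteq C$ containing $\rho$ and a family of normal sections, strong over $0$, such that the pattern of each section is the restriction of $\beta_\rho$. If $\rho$ is free, the ties within $\beta_\rho$ are forced.
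\end{prop}

If $\rho$ is free, then $\cN_\rho$ itself works: its sections are reduced, so the pattern consists of $\rho$ and the letters whose tie with $\rho$ is forced. In the next two subsections $\rho$ is tame.

\subsection{Boolean operations on patterns}
A \emph{background} is a reduced section in which the letters in $\Pi$ are negative and those in $L\setminus\Pi$ are positive. There is a family $\cZ$ of backgrounds that is strong over $0$. To see this, take the iterated splice of the families $\cN_j$, for $j\in\Pi$, and $\cS$. In it $\Pi$ precedes $L\setminus\Pi$. Then reassign the top values and canonise.

Let $x$ be normal, let $z$ be a background, and put $\tilde x=p(z,p(x,z))$. Ties between pure letters that are governed by $z$ survive: for tame letters by Lemma~\ref{lem:tame}, and for free letters because they are forced. So the top letters of $\tilde x$ are ordered as in $z$, with two exceptions. The pattern of $x$ has moved, as one tied set, to just above $\Pi$, and ties between impure letters may be broken. Define coordinates $\xi(x,z)$ as follows. Letters in the pattern get the value $0$, the other pure letters get $z_j$, impure letters get the value $(z_j,\tilde x_j)$ infinitesimally close to $z_j$, and loose letters keep their values from $\tilde x$. By Lemma~\ref{lem:coord}, $\iota\xi(x,z)\sim\tilde x$. We call this section the \emph{tidy form} of $x$, and embed it into $\Q$ so that it is normal with the pattern of $x$. The type over $0$ of each of its elements is determined by the pattern.

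A Boolean function is \emph{realisable} if some map sends normal sections, together with a background, to a normal section whose pattern is obtained by applying the function to their patterns letter by letter. By Lemma~\ref{lem:canon} the map can be chosen canonical over $0$ in all arguments and in the output. The realisable functions form a clone. It contains the constant $0$, because backgrounds are normal.

\begin{lem}\label{lem:boolean}
One of $x\wedge y$, $x\vee y$, and $x+y+z$ (modulo $2$) is realisable.
\end{lem}
\begin{proof}
For normal $x^1,\dots,x^6$ and a background $z$, the coordinates $\xi(x^i,z)$ form a bundle at each variable. Applying $F$ yields a section. If a variable has no letter in any of the six patterns, then by Proposition~\ref{prop:regular} its letters in $L\setminus\Pi$ are mapped above $\delta(0)$. Otherwise, let $\eps\neq0$ record the patterns that contain its letter $j\in C$. By Proposition~\ref{prop:theta}, $j$ is mapped above $\delta(0)$ or to $\theta_\eps(z_j)$, and the later letters are mapped above $j$. For $\eps=(1,\dots,1)$ the function $\theta_\eps$ is constant with value $\delta(0)$. Apply Lemma~\ref{lem:pieces} to the values $\theta_\eps(b)$ and consider the lowest piece.

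Suppose first that it is a point $\theta$. Moving $\theta$ to $0$, we realise the characteristic function $\phi$ of the non-empty set $\{\eps\mid\theta_\eps=\theta\}$, and $\phi(0,\dots,0)=0$. Suppose that $\phi$ is a projection, so that $\theta=\delta(0)$. Let $t,s$ have the same coordinates except that $\rho$ is $0$ in $t$ and positive in $s$. Applying~\eqref{eq:olsak} to the pairs $(t,t)$ and $(t,s)$, we see that $\rho$ is mapped to $\delta(0)$ for all three argument lists or for none. This is impossible for a projection. So $\phi$ is not essentially unary. By Post's theorem~\cite{Post}, the clone contains $\wedge$, $\vee$, the minority $x+y+z$, or the majority. The majority together with $0$ yields $\wedge$.

Otherwise, some $\theta_\eps$ is strictly monotone with all values below $\delta(0)$. Let $\Phi(x,z)$ be the output for the input with $x$ in the positions where $\eps_i=1$ and $z$ elsewhere. For any section $w$, the section $p(z,q(w,z))$ is reduced, begins with $\Pi$, and orders $L\setminus\Pi$ as $w$ does, with the same ties between tame letters. Reassigning its top values, we obtain a background $z^w$ in which each $j\in C$ has the value $\gamma(w_j)$, for a fixed increasing function $\gamma$. For normal $x,y$, put $w=\Phi(x,z^y)$. In $\Phi(x,z^w)$ a letter $j$ in the pattern of $x$ has the value $\theta_\eps\gamma\theta_\eps\gamma(y_j)$, which increases strictly with $y_j$. Every other letter in $L\setminus\Pi$ is above $\delta(0)$ or above such a letter. Moving $\theta_\eps\gamma\theta_\eps\gamma(0)$ to $0$, we realise $\wedge$.
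\end{proof}

Suppose that $\vee$ is realisable. Apply an iterate of it, with backgrounds from $\cZ$, to all families $\cN_\rho|u$, where $u$ is a section on one variable. The pattern of the result is the set of letters that belong to the pattern of some section of $\cN_\rho$. For $\wedge$ it is the set of letters that always belong to the pattern. In both cases Proposition~\ref{prop:block} follows from Lemma~\ref{lem:strong}.

\subsection{The affine case}
Let $m$ be a map that realises $x+y+z$, has tidy outputs, and is canonical over $0$. In this subsection all types are over $0$. Take a parity solution $\sigma$ of $\cN_\rho$. Let $\beta_\rho$ consist of the letters $j\in C$ that belong to the pattern of an odd number of the types in $\sigma_{\{v\}}$, where $v$ is the variable of $j$. Then $\rho\in\beta_\rho$. We first construct a family with this pattern and then make it strong.

Consider all $U\subseteq W$ with $|W|\leq\ell'$ and all sections $w,w'$ of $\cN_\rho$ on $W$ whose restrictions to $U$ have the same type. Choose $\alpha\in G_0$ such that $\alpha w'$ and $w$ agree on $U$. The union of $\cN_\rho|w$ and $\alpha(\cN_\rho|w')$ is a family, which we call a \emph{switch}. It has one section on $U$, and the sections $w$ and $\alpha w'$ on $W$. Add a copy of $\cN_\rho$ if necessary to make the number of switches odd. Let $Y_U$ be the set of tuples that contain one section on $U$ from each switch and whose types add up to $\sigma_U$.

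Restriction maps $Y_W$ into $Y_U$, and we claim that it is onto. Extend the components of a tuple in $Y_U$ arbitrarily. The sum of their types differs from $\sigma_W$ by a sum whose restriction to $U$ vanishes. This difference splits into disjoint pairs of types with equal restrictions. For each pair, change the extension in a corresponding switch. This proves the claim. Since $Y_\emptyset\neq\emptyset$, all $Y_U$ are non-empty. Applying an iterate of $m$ to these tuples, with backgrounds from $\cZ$, gives a family $\cX$ with the pattern $\beta_\rho$.

Let $T_U$ be the set of types obtained by one or more nested applications of $m$ to types of sections on $U$ from $\cN_\rho$, with backgrounds from $\cZ$. The types of $\cX$ lie in these sets. Conditioning all ingredients on $U$ shows that each $\tau\in T_U$ is the type of the only section on $U$ of a family $\cS_\tau$ that is strong over $0$ and has all its types in the sets $T_{U'}$. Let $T^\beta_U\subseteq T_U$ consist of the types with the pattern $\beta_\rho$.

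Fix $U$, and let $K$ be the number of pairs of letters of $U$. Take an iterate $M$ of $m$ with an odd number $n>2K$ of normal arguments, and fix its backgrounds to one section on $U$. Let the normal arguments range over $T^\beta_U$. On each variable they then range over a single orbit of $G_0$. So each output letter has a fixed word, and two output letters are compared by scanning a fixed list of comparisons, each within one argument, until one of them is not a tie. Scan these $K$ lists in turn. If we reach a comparison in an argument that is not yet fixed, and it is not a tie for some $\tau\in T^\beta_U$, fix this argument to $\tau$ and stop scanning the list. In the end at most $K$ arguments are fixed, and the type of the output does not depend on the others.

Feed $\cS_\tau$ into each argument fixed to $\tau$, and the same section into one unfixed argument. Feed any such family into the remaining arguments but one, again in equal pairs. Take the backgrounds from $\cZ$ conditioned on $U$. Since equal pairs cancel, $M$ preserves the pattern of the last argument on all variables. On $U$, the type of its output is the same for all last arguments in $T^\beta_U$.

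Apply these maps to $\cX$ one after another, for all $U$ with $|U|\leq\ell'$. The result is a family with the pattern $\beta_\rho$. On each $U$, the type of its sections is a function of the types of the sections taken from the strong families, and does not depend on the section of $\cX$. Hence the proof of Lemma~\ref{lem:strong}(2) shows that it is strong over $0$. This completes the proof of Proposition~\ref{prop:block}.

\subsection{The smaller system}
\begin{proof}[Proof of Proposition~\ref{prop:round}]
List the letters $\rho$ of a class $L$ by increasing $\min(\rho)$, with the impure ones first among those of equal $\min$. Take $\cN_\rho$ for impure $\rho$, and the family from Proposition~\ref{prop:block} for pure $\rho$. Form the iterated splice of these families, with $\cS$ innermost. Then do the same for the next class, with the previous result innermost, and so on.

In the resulting strong family, each class is partitioned into linearly ordered \emph{cells} that do not depend on the section. A cell either consists of all impure letters with a given value of $\min$, or it is the part of some $\beta_\rho$ not covered by earlier sets. It contains at most one letter of each variable. Letters in different cells are strictly ordered as their cells are. The letters in a pure cell are tied, by Lemma~\ref{lem:tame} or because their ties are forced. Let $R^\circ_U$ be the set of all sections in $R_U$ with these two properties.

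Let $\pr$ be the projection to the impure top letters and the loose letters. A variable with a non-constant letter has a pure letter, so the new dimensions satisfy $k'_v\leq\max(k_v-1,0)$. Put $R'_U=\pr(R^\circ_U)$. The projection of our family is a strong family of this system.

For $y\in\qup{k'_v}$, let $\emb(y)$ be the element of $D_v$ with the following coordinates. A pure letter has the value $(\text{its cell},0)$, an impure letter $j$ has the value $(\text{its cell},y_j)$, and a loose letter $i$ has the value $y_i$. By Lemma~\ref{lem:coord}, $\emb(\pr(x))\sim x$ for all $x\in R^\circ_U$. So $\emb$ turns solutions of the new system into solutions of the old one.

Finally, put $f'(y^1,\dots,y^6)=\pr f(\emb y^1,\dots,\emb y^6)$. This map is uniform and satisfies~\eqref{eq:olsak}. The coordinates of the $\emb y^i$ form bundles in which all pure letters are steady. So if all $y^i$ are in $R'_U$, Proposition~\ref{prop:regular} shows that $f(\emb y^1,\dots,\emb y^6)\in R^\circ_U$. Hence $f'$ is an operation of the new system.
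\end{proof}

\section{Complexity Classification}

\begin{thm}\label{thm:width}
For all $k$ and $r$ there is an $\ell$ such that every system of arity $r$ with all $k_v\leq k$ that has a uniform Ol\v{s}\'ak operation and a strong $\ell$-family has a solution.
\end{thm}
\begin{proof}
If $k=0$, there is only one assignment, and it is a solution as soon as an $r$-family exists. The induction step is Proposition~\ref{prop:round}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A satisfiable instance with variables $V$ has a solution with entries in $[k|V|]$, so $\Csp(\bB)$ is in NP. If $\bB$ has no Ol\v{s}\'ak polymorphism modulo $G$, then $\Csp(\bB)$ is NP-hard by Theorem~\ref{thm:hard}.

Otherwise it has a uniform one. Let $r\geq2$ bound the arities of $\bB$. An instance defines a system with $k_v=k$, in which $R_U$ consists of the assignments that satisfy all constraints within $U$. The polymorphism is a uniform Ol\v{s}\'ak operation of this system. Take $\ell$ from Theorem~\ref{thm:width}. The instance is satisfiable if and only if the system has a strong $\ell$-family with entries in $[k|V|]$. By Lemma~\ref{lem:strong}(3) this can be decided in polynomial time.
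\end{proof}

\begin{cor}\label{cor:main}
Let $\bB$ be a countable structure with a finite relational signature. Then $\Csp(\bB)$ is in P or NP-complete in each of the following cases.
\begin{enumerate}
\item $\bB$ is preserved by a transitive action of $\Aut(\Q;<)$.
\item $\bB$ has the domain $\binom{\Q}{k_1}\times\dots\times\binom{\Q}{k_m}$ and is preserved by $\Aut(\Q;<)^m$.
\item $\bB$ has the domain $\binom{\N}{k_1}\times\dots\times\binom{\N}{k_m}$ and is preserved by $\Sym(\N)^m$.
\end{enumerate}
\end{cor}
\begin{proof}
Cases (1) and (2) follow from Proposition~\ref{prop:actions} and Theorem~\ref{thm:main}. Case (3) becomes a special case of (2) when $\N$ is identified with $\Q$.
\end{proof}

For $m=1$, case (3) is the complexity dichotomy of~\cite{BB}.

\section{Conclusion and Open Problems}
We have proved the P versus NP-complete dichotomy for all structures on which $\Aut(\Q;<)$ acts transitively. The natural goal is the dichotomy for all structures with a first-order interpretation in $(\Q;<)$, that is, for actions with finitely many orbits. We do not reach it. That class contains all finite structures, whereas our class can only produce Boolean problems in Section~\ref{sec:fix}. We use transitivity to give each output letter of a canonical operation a single word. With several orbits the word depends on the orbits of the arguments, and then neither our construction of splices nor our treatment of the affine case applies as it stands.

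The structures without an Ol\v{s}\'ak polymorphism modulo $\Aut(\Q;<)$ are expected to primitively positively construct all finite structures. For the reducts of $\bJ(k)$ with an NP-hard CSP such constructions are given in~\cite{BB}; we have not proved the statement for $\bJ^<(k)$.

Finally, the number $\ell$ in Theorem~\ref{thm:width} grows with $k$ in our proof, and we have not tried to optimise it. Is there a bound that depends only on the arity $r$?

\end{document}
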